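\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PR}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Nm}{\mathrm{N}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[The linear flow among the primes]{The linear flow among the Gaussian and Eisenstein primes in the small-scatterer limit}
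\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a particle moving among small discs centered at the Gaussian or Eisenstein primes. We prove that its motion obeys the linear Boltzmann equation in the small-scatterer limit. For Gaussian primes we also prove that, from every point outside a set of Hausdorff dimension at most one, the free path length is asymptotically exponential and the directions of the primes have Poisson statistics. All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}\label{Sect1}

Identify the plane with $\C$ and let $\OO$ be one of the rings $\Z[i]$ and $\Z[\zeta]$, $\zeta=e^{i\pi/3}$. Denote by $w\in\{4,6\}$ its number of units and by $\PR$ its set of prime elements. Place a disc of radius $\eps$ at every point of $\PR$. A particle leaves $x\in\C$ with unit speed in the direction $\omega\in\T=\R/2\pi\Z$ and is reflected specularly by the discs. The time $\tau_\eps(x,\omega)$ of its first collision is the \emph{free path length}. At distance about $Q$ from the origin the primes have density $w/(2\pi\log Q)$, so the natural unit of length is
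\begin{equation*}
\ell_\eps=\frac{\pi\log(1/\eps)}{w\eps}.
\end{equation*}
We determine the limit as $\eps\to0^+$ of
\begin{equation}\label{1.1}
\PP_\eps(x,\xi)=\frac1{2\pi}\big|\{\omega\in\T:\tau_\eps(x,\omega)>\xi\ell_\eps\}\big|,\qquad \xi\ge0,
\end{equation}
and the limit law of the whole trajectory.

The honeycomb $\{m+n\zeta: m\not\equiv n \pmod 3\}$ is what remains of $\Z[\zeta]$ after one step of the sieve of Eratosthenes, the removal of the multiples of $1+\zeta$. Its limiting free path distribution was computed by Boca and Gologan \cite{BG} for a particle starting at the center of a hexagon, and by Boca \cite{Bo} for a random starting point. Boca also raised the question of a fixed generic starting point. The distribution in \cite{Bo} has a tail of order $1/\xi$, as for the square lattice \cite{BZ2}. Such tails rule out the linear Boltzmann equation \cite{Go}, and periodic sets and quasicrystals lead to other transport processes \cite{CG,MS1,MS2,MS3}. The linear Boltzmann equation has been derived for Poisson configurations \cite{Gv,BBS} and for randomly diluted lattices \cite{CPR}. We know of no earlier derivation for an explicitly given set of scatterers. Here we carry the sieve to the end and show that the primes are such a set.

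The difficulty is that asymptotic formulas for the relevant tuples of primes are not available. The Poisson law for primes in short intervals is deduced from the Hardy--Littlewood conjectures \cite{Ga}. Unconditional substitutes average over linear families of patterns \cite{GT} or over random polynomials \cite{KWX}. The primes close to a line differ by small combinations of a \emph{basis} of $\OO$, and this is not a linear family. We shall do without such formulas. The main results are the following.

\begin{theorem}\label{T1}
Let $\OO=\Z[i]$. There is a set $E\subset\C$ of Hausdorff dimension at most $1$ such that the following hold for all $x\notin E$ and $\xi>0$.

{\rm (i)} $\lim_{\eps\to0^+}\PP_\eps(x,\xi)=e^{-\xi}$.

{\rm (ii)} Consider the $n=n(Q)$ directions $\arg(p-x)\in\T$, where $p\in\PR$ and $|p|\le Q$. If $\omega$ is uniform in $\T$, the number of directions in $[\omega,\omega+2\pi\xi/n]$ converges in law, as $Q\to\infty$, to a Poisson variable of mean $\xi$. The proportion of gaps between consecutive directions which exceed $2\pi\xi/n$ tends to $e^{-\xi}$.
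\end{theorem}

For the second result let $\ell_\eps\xi_j$ be the length of the $j$th flight. Let $b_j\in[-1,1]$ be the impact parameter of the $j$th collision, so that this collision turns the velocity by $\pi-2\arcsin b_j$.

\begin{theorem}\label{T2}
Let $\OO$ be either ring. Start the particle at $\ell_\eps q$ in the direction $\omega_0$, where $(q,\omega_0)$ has a probability density $f_0$ on $\C\times\T$. For every $n$, as $\eps\to0^+$, the law of $(q,\omega_0,\xi_1,b_1,\ldots,\xi_n,b_n)$ converges weakly to
\begin{equation*}
f_0(q,\omega_0)\,dq\,d\omega_0\ \prod_{j=1}^n\tfrac12e^{-\xi_j}\,d\xi_j\,db_j .
\end{equation*}
Hence, when length and time are measured in units of $\ell_\eps$, the law of the particle at time $t$ converges weakly to the solution, with initial value $f_0$, of the linear Boltzmann equation
\begin{equation}\label{1.2}
\partial_tf+(\cos\omega,\sin\omega)\cdot\nabla_qf=\frac12\int_{-1}^1\big(f(t,q,\omega+\pi-2\arcsin b)-f(t,q,\omega)\big)\,db .
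\end{equation}
\end{theorem}

Theorem \ref{T1}(ii) concerns arcs of length about $(\log X)/X$, where $X=Q^2$. For an observer at the origin, primes are known to be equidistributed in almost all arcs of length $X^{-3/5+\delta}$ \cite{HLR}, and to occur in almost all arcs of length $(\log X)^{2+\delta}/X$ under GRH \cite{RW}. The directions of all lattice points are not Poisson distributed, even for a typical observer \cite{BZ1,MS1}.

About correlations of primes the proof uses only the upper bound sieve, which overestimates the number of $k$-tuples by a factor $(Ck)^k$. The primes near a random line form a point process whose limits are invariant under shears. We show that this invariance, together with two moments, turns the upper bounds into asymptotics.

A shear-invariant point process is dual to a stationary line process. Davidson \cite{Da} conjectured that such processes are mixtures of Poisson processes when they have no parallel lines. This is false in general \cite{Ka2}, and was proved under regularity assumptions on the conditional intensity by Papangelou \cite{Pa} and Kallenberg \cite{Ka1}. The sieve does not give access to the conditional intensity. In Section \ref{Sect5} we use instead a sampling argument, adapted from the lower bound of Katz and Trevisan \cite{KT} for locally decodable codes.

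The method gives no rate of convergence. It also does not decide whether any particular point, such as the origin, can be left out of $E$.

\section{Translating the problem to the primes near a random line}\label{Sect2}

For large $Q$ put
\begin{equation*}
\varrho=\frac{w}{2\pi\log Q},\qquad \eta=\frac1{\varrho Q}.
\end{equation*}
By Hecke's prime number theorem in sectors \cite{He},
\begin{equation}\label{2.1}
\frac1{\varrho Q^2}\sum_{p\in\PR}\delta_{p/Q}\longrightarrow\text{Lebesgue measure}\qquad\text{vaguely as }Q\to\infty.
\end{equation}
Thus a $Q\times\eta$ rectangle holds one prime on average. When $Q=\ell_\eps$ we have $\eta\sim2\eps$.

Write $v_\omega=\Im(e^{-i\omega}v)$ for $v\in\C$, and let $(\omega,u)$ denote the oriented line $\{v:v_\omega=u\}$. The primes seen from this line form the set
\begin{equation*}
\Xi_Q(\omega,u)=\left\{\left(\frac{\Re(e^{-i\omega}p)}{Q},\ \frac{p_\omega-u}{\eta}\right):p\in\PR\right\}\subset\R^2 .
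\end{equation*}
Points of $\R^2$ are written $z=(t,y)$. We denote by $\Xi(B)$ the number of points of $\Xi$ in $B$ and by $|B|$ the Lebesgue measure of $B$. Configurations carry the vague topology, and Poisson processes have intensity one. We refer to \cite{LP} for the basic facts on point processes.

Both main results will be deduced from the next one, which is proved in Sections \ref{Sect3}--\ref{Sect5}.

\begin{theorem}\label{T3}
Fix $x\in\C$ and $S>0$, and choose $(\omega,u)$ uniformly in the band $|u-x_\omega|\le Sr$. As $Q\to\infty$, $\Xi_Q(\omega,u)$ converges in law to the Poisson process on $T\times\R$ in each of the following cases:
\begin{itemize}
\item[(A)] $\OO$ is either ring, $x=0$, $r=Q$ and $T=\R$;
\item[(B)] $\OO=\Z[i]$, $r=(\log Q)^{-B}$ with $B>0$ fixed, and $T=(0,\infty)$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T1}]
We first remove the average over $u$, using Kaufman's Fourier approach to the projection theorem \cite{Ma}. Let $0\le\phi\in C_c((0,\infty)\times\R)$ and put
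\begin{gather*}
F_Q(\omega,u)=\exp\Big(-\sum_{z\in\Xi_Q(\omega,u)}\phi(z)\Big),\qquad
L_Q(x)=\int_\T F_Q(\omega,x_\omega)\,\frac{d\omega}{2\pi},\\
\bar L_Q(x)=\int_\T\int_{-r}^rF_Q(\omega,x_\omega+s)\,\frac{ds\,d\omega}{4\pi r},
\end{gather*}
with $r=(\log Q)^{-B}$. By case (B), $\bar L_Q(x)\to L:=\exp(-\int(1-e^{-\phi}))$ for all $x$ and $B$. Let $Q_j=e^{\sqrt j}$, and let $E_\phi$ be the Borel set of $x$ for which $L_{Q_j}(x)\not\to L$.

Suppose that $\dim E_\phi>1$. By Frostman's lemma $E_\phi$ carries a compactly supported probability measure $\mu$ with $\iint|x-x'|^{-\beta}\,d\mu\,d\mu<\infty$ for some $\beta\in(1,2)$. Let $\nu=\operatorname{sgn}(L_Q-\bar L_Q)\,\mu$, and let $\nu_\omega$ be its image under $x\mapsto x_\omega$. The Fourier formula for the energy, applied to the positive and negative parts of $\nu$, gives
\begin{equation*}
\int_\T\int_\R|\widehat{\nu_\omega}(\lambda)|^2|\lambda|^{\beta-1}\,d\lambda\,d\omega\ll_\mu1 .
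\end{equation*}
In particular $\nu_\omega\in L^2(\R)$ for almost all $\omega$. Let $\psi_r$ be the uniform density on $[-r,r]$. Then $|1-\widehat{\psi_r}(\lambda)|^2\ll|r\lambda|^{\beta-1}$. Since $0\le F_Q\le1$ and all supports are bounded, Cauchy--Schwarz and Plancherel give
\begin{equation*}
\int|L_Q-\bar L_Q|\,d\mu\ll_\mu\Big(\int_\T\|\nu_\omega-\nu_\omega*\psi_r\|_2^2\,d\omega\Big)^{1/2}\ll_\mu r^{(\beta-1)/2}.
\end{equation*}
For $B=8/(\beta-1)$ and $Q=Q_j$ the right side is $j^{-2}$. Hence $L_{Q_j}\to L$ $\mu$-almost everywhere, which is a contradiction.

Let $E$ be the union of $\PR$ and the sets $E_\phi$, where $\phi$ runs over a countable family which determines convergence in law. Then $\dim E\le1$. For $Q_j\le Q\le Q_{j+1}$ the set $\Xi_Q$ is the image of $\Xi_{Q_j}$ under a diagonal map which tends to the identity. So for $x\notin E$ and $\omega$ uniform, $\Xi_Q(\omega,x_\omega)$ converges to the Poisson process on $(0,\infty)\times\R$.

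(i) Take $Q=\ell_\eps$. The ray meets a disc centered at a prime ahead of $x$ exactly when $|y|\le\eps/\eta=\frac12+o(1)$, and it does so at time $Qt+O_x(1)$. The discs with $|p-x|\le\delta Q$ obstruct a set of directions of measure
\begin{equation*}
\ll\eps\sum_{|p-x|\le\delta Q}|p-x|^{-1}\ll\delta+o(1).
\end{equation*}
Thus, up to $O(\delta)+o(1)$, $\PP_\eps(x,\xi)$ is the probability that the Poisson process avoids $[\delta,\xi]\times[-\frac12,\frac12]$. Let $\delta\to0$.

(ii) By \eqref{2.1}, $2\pi/n\sim2\eta/Q$. The primes with $|p|\le\delta Q$ contribute $O(\delta^2\xi)$ to the mean number of directions in the arc. Up to $o(1)$ in the boundary, the others are counted when $\delta\le t\le1$ and $0\le y\le2\xi t$. This region has area $\xi(1-\delta^2)$, and the Poisson law follows.

If the gaps are $2\pi g_j/n$, the arc is empty with probability $\frac1n\sum_j(g_j-\xi)_+$. These convex functions of $\xi$ tend to $e^{-\xi}$, so their right derivatives tend to $-e^{-\xi}$. This is the statement about gaps.
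\end{proof}

\section{Some sieve and prime number estimates}\label{Sect3}

Let $\kappa$ be the covolume of $\OO$. The letters $\dd$ and $\pp$ denote nonzero ideals and prime ideals. An \emph{$\omega$-rectangle of size $a\times b$} has a side of length $a$ parallel to $e^{i\omega}$ and a side of length $b$ perpendicular to it.

Let $0<h\le Q$ with $Qh\ge1$. We call $\omega$ \emph{$h$-good} if no $\alpha\in\OO\setminus\{0\}$ satisfies
\begin{equation*}
|\Re(e^{-i\omega}\alpha)|\le Q(Qh)^{-2/3},\qquad|\alpha_\omega|\le h(Qh)^{-2/3}.
\end{equation*}

\begin{lemma}\label{L1}
The directions which are not $h$-good have measure $O((Qh)^{-1/3})$. If $\omega$ is $h$-good and $R$ is an $\omega$-rectangle of size at most $CQ\times Ch$, then for all $\beta\in\OO$ and all $\dd$
\begin{equation*}
\#\big(R\cap(\beta+\dd)\big)=\frac{|R|}{\kappa\,\Nm\dd}+O_C\big((Qh)^{2/3}\big).
\end{equation*}
\end{lemma}

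\begin{proof}
Only the $\alpha$ with $|\alpha|\le2Q(Qh)^{-2/3}$ matter, and each excludes directions of measure $O(h(Qh)^{-2/3}/|\alpha|)$. Summing over $\alpha$ proves the first claim.

For the second, rescale the two sides by $Q$ and $h$. Then $\dd$ becomes a lattice whose shortest vector has length $\lambda\ge(Qh)^{-2/3}$. Count along the lines of the coset which are parallel to that vector. They are $\gg\lambda$ apart, and a chord of length $l$ holds $l/\lambda+O(1)$ points. The chord lengths are bounded and unimodal, so the total error is $O_C(1+1/\lambda)$.
\end{proof}

\begin{lemma}\label{L2}
Let $\mathcal A\subset\OO$ be finite, and suppose that
\begin{equation*}
\big|\#(\mathcal A\cap(\beta+\dd))-V/\Nm\dd\big|\le C_0V^{2/3}\qquad\text{for all }\beta\in\OO\text{ and all }\dd.
\end{equation*}
Let $2\le Z\le V^{1/(27k)}$, and forbid $\nu(\pp)\le k$ residue classes modulo each $\pp$ with $\Nm\pp\le Z$. If $V\ge V_0(k,C_0)$, the number of elements of $\mathcal A$ in no forbidden class is at most
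\begin{equation*}
3V\prod_{\Nm\pp\le Z}\Big(1-\frac{\nu(\pp)}{\Nm\pp}\Big).
\end{equation*}
\end{lemma}

\begin{proof}
Call the product $P$. We may assume $P\ne0$, and then $P\gg_k(\log V)^{-k}$. Apply Selberg's sieve \cite[Chapter 7]{FI} with weights supported on $\Nm\dd\le D=V^{1/9}$. The weights are at most $1$ in absolute value, so the remainder is $O_{k,C_0,\delta}(D^{2+\delta}V^{2/3})$. The number in question is therefore at most
\begin{equation*}
\frac VG+O_{k,C_0}(V^{9/10}),\qquad G=\sum_{\Nm\dd\le D}\ \prod_{\pp\mid\dd}\frac{\nu(\pp)}{\Nm\pp-\nu(\pp)},
\end{equation*}
where $\dd$ runs over squarefree products of the sieving primes.

Form $\dd$ at random, including each $\pp$ independently with probability $\nu(\pp)/\Nm\pp$. Then $GP=\PP(\Nm\dd\le D)$, while $\E\log\Nm\dd\le k(\log Z+O(1))\le\frac12\log D$. Markov's inequality gives $GP\ge\frac12$.
\end{proof}

For $\OO=\Z[i]$ consider the Hecke characters $\chi_k(\alpha)=(\alpha/|\alpha|)^{4k}$. We use two results on the zeros $\rho=\beta+i\gamma$ of $L(s,\chi_k)$, due to Kubilius and Ricci, in the form stated in \cite[Theorems 2 and 3]{HLR}.

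\begin{lemma}\label{L3}
Let $K,H\ge2$ with $H=o(K)$. The zeros with $1\le k\le K$ and $|\gamma|<H$ satisfy $1-\beta\gg(\log K\log\log K)^{-3/4}$. For $\sigma\ge\frac12$, the number of them with $\beta\ge\sigma$ is $\ll HK^{10(1-\sigma)/3}(\log K)^{O(1)}$.
\end{lemma}

\begin{lemma}\label{L4}
In both cases of Theorem \ref{T3}, for compact intervals $J\subset T$ and $I\subset\R$,
\begin{equation*}
\frac\eta r\,\#\big\{p\in\PR:\Re(e^{-i\omega}p)\in QJ,\ p_\omega-x_\omega\in rI\big\}\longrightarrow|J|\,|I|\qquad\text{in }L^2(\T,d\omega).
\end{equation*}
\end{lemma}

\begin{proof}
Case (A) follows from \eqref{2.1} by bounded convergence.

In case (B) put $X=Q^2$, $\LL=\log X$, $K=X^{11/20}$ and $\Delta=r/\LL$. Let $\Phi$ be smooth and supported in a fixed compact subset of $(0,\infty)$, with $\Phi^{(m)}\ll_m\Delta^{-m}$. Put
\begin{equation*}
\psi_k=\sum_\pp\Phi(\Nm\pp/X)\chi_k(\pp)\log\Nm\pp .
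\end{equation*}
For $1\le|k|\le K$ the explicit formula (see \cite[Section 4]{RW}) gives
\begin{equation*}
\psi_k=-\sum_\rho\widetilde\Phi(\rho)X^\rho+O(X^{1/2}\LL^{O(1)}),
\end{equation*}
where the Mellin transform satisfies $\widetilde\Phi(\rho)\ll\LL^{O(1)}(1+|\gamma|)^{-10}$. There are $O(\log(|k|+|\gamma|+2))$ zeros per unit height, so
\begin{equation*}
|\psi_k|^2\ll\LL^{O(1)}\Big(X+\sum_\rho X^{2\beta}(1+|\gamma|)^{-10}\Big).
\end{equation*}
Sum over $k$. The term $X$ and the zeros with $\beta<\frac12$ or $|\gamma|>K^{1/2}$ contribute $O(X^{8/5})$. Split the other zeros dyadically in $\gamma$ and into ranges of length $1/\LL$ in $\beta$. Since $X^{2\sigma}K^{10(1-\sigma)/3}=X^{2-(1-\sigma)/6}$, Lemma \ref{L3} yields
\begin{equation*}
\sum_{1\le|k|\le K}|\psi_k|^2\ll X^2\exp(-\LL^{1/5}).
\end{equation*}
Also $\psi_0=X\int\Phi+O(X\exp(-\LL^{1/5}))$ by the prime ideal theorem.

Fix $f\in C_c^\infty(\R)$, let $M\asymp Q/r$, and put
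\begin{equation*}
D(\theta)=\sum_{p\in\PR}\Phi(|p|^2/X)\,f\big(M(\arg p-\theta)\big)\log|p|^2 ,
\end{equation*}
with $\arg p-\theta$ taken in $(-\pi,\pi]$. Expand $D$ in a Fourier series. The frequencies $4k$ with $|k|>K$ are negligible because $K/M\ge X^{1/21}$. By Parseval's identity,
\begin{equation}\label{3.1}
\Big\|D-\frac{2X}{\pi M}\int\Phi\int f\Big\|_2\ll\frac XM\exp\big(-\tfrac12\LL^{1/5}\big).
\end{equation}

Now fix smooth $\Phi^*,f\ge0$ which both majorize, or both minorize, the indicators of $\{t^2:t\in J\}$ and of $I$, with a little room at the endpoints. Write $\Phi^*$ as a sum of $O(1/\Delta)$ functions $\Phi_j\ge0$ as above, each supported in an interval of length $O(\Delta)$. Choose $R_j$ so that $|p|=R_j(1+O(\Delta))$ when $\Phi_j(|p|^2/X)\neq0$. For such $p$ with $\arg p-\omega=O(1/Q)$ we have $\Re(e^{-i\omega}p)=|p|+o(1)$ and
\begin{equation*}
p_\omega-x_\omega=R_j(\arg p-\theta_j)+O(\Delta),\qquad\theta_j=\omega+x_\omega/R_j .
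\end{equation*}
As $\Delta=o(r)$, the count in the lemma is bounded above, or below, by $(1+o(1))\LL^{-1}\sum_jD_j(\theta_j)$, where $D_j$ is formed with $\Phi_j$ and $M=R_j/r$. Each map $\omega\mapsto\theta_j$ has derivative $1+o(1)$. By \eqref{3.1} this bound equals
\begin{equation*}
\frac{2Qr}{\pi\LL}\int\frac{\Phi^*(v)}{\sqrt v}\,dv\int f=\frac r\eta\int_0^\infty\Phi^*(t^2)\,dt\int f ,
\end{equation*}
up to an error $o(r/\eta)$ in $L^2$. Let $\Phi^*$ and $f$ tend to the indicators.
\end{proof}

\section{Correlations of the primes near a random line}\label{Sect4}

In this section $\Xi_Q$ is the random set of Theorem \ref{T3}, in either case. Note that $\eta=o(r)$. Let $\mathcal G$ be the set of directions which are both $\eta$-good and $r$-good. By Lemma \ref{L1}, $\PP(\omega\in\mathcal G)\to1$.

\subsection{The first two moments}

\begin{lemma}\label{L5}
For compact intervals $J\subset T$ and $I\subset\R$, the conditional mean $\E[\Xi_Q(J\times I)\mid\omega]$ tends to $|J||I|$ in $L^2(\T)$.
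\end{lemma}

\begin{proof}
A prime with $t\in J$ contributes at most $\eta|I|/(2Sr)$. For fixed $\delta>0$ and large $Q$ it contributes exactly this amount if $|p_\omega-x_\omega|\le(S-\delta)r$, and nothing if $|p_\omega-x_\omega|>(S+\delta)r$. Apply Lemma \ref{L4}.
\end{proof}

\begin{lemma}\label{L6}
For disjoint compact intervals $J_1,J_2\subset T$,
\begin{equation*}
\limsup_{Q\to\infty}\E\big[\Xi_Q(J_1\times[0,1])\,\Xi_Q(J_2\times[0,1])\big]\le|J_1||J_2| .
\end{equation*}
\end{lemma}

\begin{proof}
We compare strips of two different widths. Let $J_j^\delta$ be the closed $\delta$-neighborhood of $J_j$. Let $n_j$ count the primes with $t\in J_j^\delta$ and $0\le p_\omega-u\le h$, and put
\begin{equation*}
\mathcal I(h,\delta)=h^{-2}\iint_{|u-x_\omega|\le(S+\delta)r}n_1n_2\,du\,d\omega .
\end{equation*}
The expectation in the lemma equals $\eta^2\mathcal I(\eta,0)/(4\pi Sr)$.

Take a pair $p_1,p_2$ which contributes to $\mathcal I(\eta,0)$, so that $|p_1-p_2|\asymp Q$. The numbers $d_j=(p_j)_\omega-u$ are coordinates on the lines of the relevant orientation, and
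\begin{equation*}
du\,d\omega=\big(|p_1-p_2|^2-(d_1-d_2)^2\big)^{-1/2}\,dd_1\,dd_2 .
\end{equation*}
So the pair contributes at most $(1+o(1))/|p_1-p_2|$.

As $(d_1,d_2)$ ranges over $[0,h]^2$, the $t$-coordinates of $p_1$ and $p_2$ vary by $O(h/Q)$, and $u-x_\omega$ varies by $O(h)$. Take $\delta$ small and $h=c\delta r$, with a small constant $c$. Then the whole square is counted in $\mathcal I(h,\delta)$, and the pair contributes at least $1/|p_1-p_2|$ there. Hence $\mathcal I(\eta,0)\le(1+o(1))\mathcal I(h,\delta)$.

For each fixed value of $(u-x_\omega)/r$, Lemma \ref{L4} gives $\eta n_j/h\to|J_j^\delta|$ in $L^2(\T)$. A wider fixed strip provides a uniform bound. Therefore
\begin{equation*}
\eta^2\mathcal I(h,\delta)/r\longrightarrow4\pi(S+\delta)|J_1^\delta||J_2^\delta| .
\end{equation*}
Let $\delta\to0$.
\end{proof}

\subsection{The higher moments}

\begin{lemma}\label{L7}
There is an absolute constant $C$ with the following property. Fix $k\ge1$ and open squares $B_1,\ldots,B_k\subset\R^2$ of side $\sigma\le1$, with sides parallel to the axes. Let $\mathcal N$ be the number of tuples of distinct points of $\Xi_Q$ in $B_1\times\cdots\times B_k$. For all large $Q$ and all $\omega\in\mathcal G$,
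\begin{equation*}
\E[\mathcal N\mid\omega]\le(Ck\sigma^2)^k .
\end{equation*}
\end{lemma}

\begin{proof}
Put $\Lambda=Q\eta\asymp\log Q$ and $Z=Q^{1/(54k)}$. Write the primes of a tuple as $\alpha+h_j$, with $h_1=0$. Then $\alpha$ lies in an $\omega$-rectangle $R$ of size $\sigma Q\times3Sr$. For $j\ge2$, $h_j$ lies in an $\omega$-rectangle $R_j$ of size $2\sigma Q\times2\sigma\eta$, and $|h_j|\ll Q$. None of these rectangles depends on $u$. Given $\omega$, each tuple is counted with probability at most $\sigma\eta/(2Sr)$.

Fix distinct $h_1,\ldots,h_k$, and let $\nu_h(\pp)$ be the number of classes they occupy modulo $\pp$. By Lemmas \ref{L1} and \ref{L2}, the number of $\alpha\in R$ with all $\alpha+h_j$ prime is at most
\begin{equation*}
\frac{9S\sigma Qr}{\kappa}\prod_{\Nm\pp\le Z}\Big(1-\frac{\nu_h(\pp)}{\Nm\pp}\Big)+O(kZ).
\end{equation*}
The last term allows for primes of norm at most $Z$. There are $O_k(\Lambda^{k-1})$ tuples $h$, and $\Lambda^kZ=o(Qr)$. Hence
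\begin{equation}\label{4.1}
\E[\mathcal N\mid\omega]\le\frac{9\sigma^2\Lambda}{2\kappa}\sum_h\prod_{\Nm\pp\le Z}\Big(1-\frac{\nu_h(\pp)}{\Nm\pp}\Big)+o(1).
\end{equation}

We have $\nu_h(\pp)=k$ except at the $O_k(\log Q)$ prime divisors of the differences $h_j-h_{j'}$. Those of norm greater than $\Lambda^2$ have $\sum1/\Nm\pp=o(1)$. By Mertens' theorem, the part of the product with $\Lambda^2<\Nm\pp\le Z$ is at most
\begin{equation}\label{4.2}
(1+o(1))\Big(\frac{2\log\Lambda}{\log Z}\Big)^k .
\end{equation}

Discard the factors with $\Lambda^{1/30}<\Nm\pp\le\Lambda^2$. Let $\mathfrak P$ be the product of the $\pp$ with $\Nm\pp\le\Lambda^{1/30}$. The remaining factors give the proportion of classes $\beta\bmod\mathfrak P$ for which all $\beta+h_j$ are prime to $\mathfrak P$. We sum this over $h$, with the sum over $\beta$ outside. The proportion of $\beta$ prime to $\mathfrak P$ is $O(1/\log\Lambda)$. For each $\beta$, Lemma \ref{L1} and Lemma \ref{L2} with $k=1$ show that
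\begin{equation*}
\#\{h_j\in R_j\cap\OO:\beta+h_j\text{ is prime to }\mathfrak P\}\ll\frac{\sigma^2\Lambda}{\log\Lambda}
\end{equation*}
for large $Q$, with an absolute implied constant.

Inserting these bounds and \eqref{4.2} in \eqref{4.1} gives $(C'\sigma^2\Lambda/\log Z)^k$ with $C'$ absolute. Finally $\Lambda/\log Z\ll k$.
\end{proof}

\subsection{The limit processes}

The $k$th factorial moment measure $\rho_k$ of a point process is the mean counting measure of its ordered $k$-tuples of distinct points. Consider the shears
\begin{equation*}
S_{a,b}(t,y)=(t,\,y-a-bt),\qquad(a,b)\in\R^2 .
\end{equation*}

\begin{lemma}\label{L8}
Along every sequence $Q\to\infty$ the processes $\Xi_Q$ are tight on $T\times\R$, and their counts in compact sets are uniformly integrable. The law of each limit $\Xi$ is invariant under all $S_{a,b}$. Each $\rho_k$ has a density bounded by $(Ck)^k$, and $\rho_1$ is Lebesgue measure.
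\end{lemma}

\begin{proof}
Tightness follows from Lemma \ref{L5}. By the same lemma the directions outside $\mathcal G$ contribute $o(1)$ to the mean counts. On $\mathcal G$ the counts are bounded in $L^2$, by Lemma \ref{L7}. This proves uniform integrability. Lemma \ref{L7} and Fatou's lemma bound $\rho_k$ on small open cubes, hence on all Borel sets. Lemma \ref{L5} now identifies $\rho_1$.

Replace $(\omega,u)$ by $(\omega+b\eta/Q,\,u+a\eta)$. This changes its law by $O(\eta/r)=o(1)$ in total variation. Since $|u|\ll Q$, it changes $\Xi_Q$ by an affine map which tends to $S_{a,b}$, uniformly in $(\omega,u)$. The invariance follows.
\end{proof}

\section{Point processes invariant under shears}\label{Sect5}

\begin{proposition}\label{P1}
Let $T$ be an open interval and let $\Xi$ be a point process on $T\times\R$ whose law is invariant under all $S_{a,b}$. Suppose that each $\rho_k$ has a density bounded by $(Ck)^k$, with $C\ge1$. Then these densities depend only on $t_1,\ldots,t_k$.
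\end{proposition}

The idea is as follows. Any further dependence would force a positive proportion of the points in a window of area about $H$ into a set of very small area. That set can be recovered from a sparse sample of the points, and the moment bound shows that no sample is so successful.

Let $q\ge1$ and let $J_0,\ldots,J_q\subset T$ be pairwise disjoint compact intervals. Let $\phi_j$ be real, smooth and supported in $J_j\times[-c,c]$, and assume that
\begin{equation}\label{5.1}
\int\phi_0(t,y)\,dy=0\qquad\text{for all }t.
\end{equation}
It suffices to prove that
\begin{equation*}
\Gamma:=\E\prod_{j=0}^q\ \sum_{z\in\Xi}\phi_j(z)=0 .
\end{equation*}
Indeed, taking for $\phi_0$ a $y$-derivative, we then find that $\partial\rho_{q+1}/\partial y_0$ vanishes on the set where $t_0,\ldots,t_q$ are distinct. That set has full measure, and $\rho_{q+1}$ is symmetric.

Implied constants may depend on $C$, $q$ and the $\phi_j$. For $l=(a,b)$ write $z\sim l$ when $t\in\bigcup J_j$ and $|y-a-bt|\le c$. Put $M(l)=1+\#\{z\in\Xi:z\sim l\}$. The law of $M(l)$ does not depend on $l$, and all its moments are finite.

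Let $H$ be large and $\square=[-H,H]^2$. Choose a constant $C_0$ so that every $z\sim l$ with $l\in\square$ lies in $W_0\cup W$, where
\begin{equation*}
W_0=J_0\times[-C_0H,C_0H],\qquad W=(J_1\cup\cdots\cup J_q)\times[-C_0H,C_0H].
\end{equation*}
For $z\in W_0$ and $z'\in W$ we have
\begin{equation}\label{5.2}
|\{l\in\square:z\sim l\}|\ll H,\qquad|\{l:z\sim l,\ z'\sim l\}|\ll1 .
\end{equation}
For a finite set $R\subset W$ define
\begin{equation*}
F_R(l)=\prod_{j=1}^q\sum_{z\in R}\phi_j(S_lz),\qquad G_R(z)=\frac1H\int_\square\phi_0(S_lz)F_R(l)\,dl .
\end{equation*}
The function $G_R$ is supported in $W_0$. We write $F$ and $G$ when $R=\Xi\cap W$. By invariance,
\begin{equation}\label{5.3}
4\Gamma=\frac1H\,\E\sum_{z\in\Xi}G(z).
\end{equation}

\subsection{The mean square of $G$}
The Fourier transform in $y$ is
\begin{equation*}
\widehat G(t,\lambda)=H^{-1}\,\widehat{\phi_0}(t,\lambda)\,\widehat{F1_\square}(\lambda,\lambda t).
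\end{equation*}
By \eqref{5.1}, $|\widehat{\phi_0}(t,\lambda)|^2\ll|\lambda|$. The map $(t,\lambda)\mapsto(\lambda,\lambda t)$ has Jacobian $|\lambda|$, so Plancherel's theorem gives
\begin{equation}\label{5.4}
\E\int G(z)^2\,dz\ll H^{-2}\int_\square\E F(l)^2\,dl\ll1 .
\end{equation}

\subsection{Recovering $G$ from a sample}
Fix $\delta\in(0,1)$. Form $R$ by keeping each point of $\Xi\cap W$ independently with probability $\beta=(\log H)^{-3}$. As the $J_j$ are disjoint, $\beta^{-q}G_R(z)$ has conditional mean $G(z)$ given $\Xi$. Adding or deleting a point $z'$ changes it by at most
\begin{equation*}
c(z,z')\ll\beta^{-q}H^{-1}\int_\square1_{z\sim l}\,1_{z'\sim l}\,M(l)^{q-1}\,dl .
\end{equation*}
Let $v(z)=\sum_{z'\in\Xi\cap W}c(z,z')^2$. Two applications of Cauchy--Schwarz with \eqref{5.2} give
\begin{equation*}
v(z)\ll\beta^{-2q}H^{-2}\int_\square1_{z\sim l}\,M^{2q-1}\,dl,\qquad
v(z)^2\ll\beta^{-4q}H^{-3}\int_\square1_{z\sim l}\,M^{4q-2}\,dl .
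\end{equation*}
Let $U=\{z\in W_0:|\beta^{-q}G_R(z)-G(z)|>\delta\}$. The bounded differences inequality \cite{Mc} shows that
\begin{equation*}
\PP(z\in U\mid\Xi)\le2e^{-2\delta^2/v(z)}\le v(z)^2/\delta^4 .
\end{equation*}
Integrate this over $z\in W_0$, and also sum it over $z\in\Xi\cap W_0$. We obtain
\begin{equation}\label{5.5}
\E\big(|U|+\Xi(U)\big)\ll_\delta\beta^{-4q}H^{-3}\int_\square\E M^{4q-1}\,dl\ll\beta^{-4q}H^{-1}\longrightarrow0 .
\end{equation}

For any finite $R\subset W$ put
\begin{equation*}
\Sigma(R)=\{z\in W_0:\beta^{-q}|G_R(z)|>2\delta\}.
\end{equation*}
Let $m=\lfloor H/(\log H)^2\rfloor$ and $A=(\log H)^{1/2}$. Call $R$ \emph{admissible} if $\#R\le m$ and $|\Sigma(R)|\le A$.

The random sample has $\E\#R\ll\beta H$ and $|\Sigma(R)|\le|U|+\delta^{-2}\int G^2$. By \eqref{5.4} and \eqref{5.5}, with probability tending to $1$ it is admissible and $\Xi(U)=0$. In that event $\Sigma(R)$ contains every $z\in\Xi$ with $|G(z)|>3\delta$.

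\subsection{The contribution of all samples}
Let $\mathcal E$ be the event that $\Xi(\Sigma(R))\ge\delta H$ for some admissible $R\subset\Xi\cap W$. Put $k=\lfloor\delta H/(8CA)\rfloor$, so that $m\le k\le\delta H/2$ for large $H$.

Count the tuples $(z'_1,\ldots,z'_n,z_1,\ldots,z_k)$ of distinct points of $\Xi$, with $0\le n\le m$, such that $R=\{z'_1,\ldots,z'_n\}\subset W$ is admissible and all $z_j$ lie in $\Sigma(R)$. On $\mathcal E$ there are at least $(\delta H/2)^k$ of them. We bound their mean number by the hypothesis on $\rho_{n+k}$, integrating first over the $z_j$. It is at most
\begin{equation*}
\sum_{n\le m}(2Ck)^{n+k}|W|^nA^k .
\end{equation*}
Therefore
\begin{equation}\label{5.6}
\PP(\mathcal E)\le(m+1)\,(2Ck|W|)^m\Big(\frac{4CkA}{\delta H}\Big)^k\le e^{O(H/\log H)}\,2^{-k}.
\end{equation}
This tends to $0$ because $k\gg_\delta H/(\log H)^{1/2}$.

\subsection{Completing the proofs}

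\begin{proof}[Proof of Proposition \ref{P1}]
Let $n_\delta$ count the $z\in\Xi$ with $|G(z)|>3\delta$. We have shown that $n_\delta<\delta H$ with probability tending to $1$. Also $n_\delta/H\le\Xi(W_0)/H$, which is bounded in $L^2$. Hence $\limsup\E n_\delta/H\le\delta$.

By \eqref{5.2} we have $G(z)^2\ll H^{-1}\int_\square1_{z\sim l}M^{2q}\,dl$, so $\E\sum_{z\in\Xi}G(z)^2\ll H$. Now \eqref{5.3} gives
\begin{equation*}
4|\Gamma|\le\frac{3\delta\,\E\Xi(W_0)}H+\Big(\frac{\E n_\delta}H\Big)^{1/2}\Big(\frac1H\,\E\sum_{z\in\Xi}G(z)^2\Big)^{1/2}.
\end{equation*}
Letting $H\to\infty$ we find $\Gamma\ll\sqrt\delta$. Since $\delta$ is arbitrary, $\Gamma=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\Xi$ be a limit of the $\Xi_Q$. By Lemma \ref{L8} and Proposition \ref{P1}, $\rho_k$ has a bounded density $m_k(t_1,\ldots,t_k)$, and $m_1=1$. By Lemma \ref{L6} and Fatou's lemma, $m_2\le1$ almost everywhere.

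Thus $\Xi(J\times[0,L])/L$ has mean $|J|$ and variance at most $|J|/L$. Each of its moments is bounded for $L\ge1$, so it tends to $|J|$ in every $L^p$, $p<\infty$. For disjoint $J_1,\ldots,J_k$ we obtain
\begin{equation*}
\int_{J_1\times\cdots\times J_k}m_k=\E\prod_{j=1}^k\frac{\Xi(J_j\times[0,L])}L\longrightarrow\prod_{j=1}^k|J_j|\qquad(L\to\infty).
\end{equation*}
So $m_k=1$ for all $k$. These are the factorial moment densities of the Poisson process, and they determine it.
\end{proof}

\section{Trajectories with several collisions}\label{Sect6}

In this section we prove Theorem \ref{T2}. Take $Q=\ell_\eps$. Starting points inside a disc have probability $o(1)$ and are ignored. Since $f_0$ can be approximated in $L^1$ by functions in $C_c$, it is enough to prove vague convergence when $(q,\omega_0)$ is distributed by Lebesgue measure.

Let $p_j$ be the center of the $j$th disc that is hit, and $\omega_j$ the direction after that collision. Put $p_0=Qq$ and $b_0=0$. Reflection preserves the signed distance $\eps b_j$ between the line of motion and $p_j$. Hence
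\begin{equation}\label{6.1}
\eps b_{j+1}=\eps b_j-(p_{j+1}-p_j)_{\omega_j},\qquad\omega_{j+1}=\omega_j+\pi-2\arcsin b_{j+1}.
\end{equation}
After $n$ collisions the particle sees the configuration
\begin{equation*}
\Xi^{(n)}=\left\{\left(\frac{\Re(e^{-i\omega_n}(p-p_n))}Q,\ \frac{(p-p_n)_{\omega_n}-\eps b_n}\eta\right):p\in\PR,\ p\ne p_n\right\}.
\end{equation*}
Fix $n\ge0$ and a continuous function $h\ge0$ of $(q,\omega_0,\xi_1,b_1,\ldots,\xi_n,b_n)$, with compact support in $\C\times\T\times((0,\infty)\times(-1,1))^n$. Define a finite measure on configurations by
\begin{equation*}
\mu_\eps(F)=\int h\cdot F(\Xi^{(n)})\,dq\,d\omega_0 .
\end{equation*}
Let $\Pi$ be the law of the Poisson process on $\R^2$. We show that every limit of $\mu_\eps$ is dominated by a multiple of $\Pi$ and is invariant under the shears $S_{0,\lambda}$.

\subsection{Domination}
Choose $L$ so that, where $h\ne0$, the first $n$ flights last at most $LQ$ in total and $|p_j|\le LQ$ for $j\le n$. We use Theorem \ref{T3}(A) with $S=L+1$. Let $F\ge0$. If $n=0$ then
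\begin{equation*}
\mu_\eps(F)\ll\E\int_{-L}^LF\big(\Xi_Q-(t,0)\big)\,dt ,
\end{equation*}
and for bounded continuous $F$ the right side tends to $2L\,\Pi(F)$.

Let $n\ge1$. The billiard flow preserves Liouville measure, whose flux through a cross-section is $du\,d\omega$. So for a function $g\ge0$ of the disc and the outgoing line,
\begin{equation}\label{6.2}
\int\sum_{\substack{\text{collisions up}\\ \text{to time }LQ}}g\ dq\,d\omega_0\le\frac LQ\sum_{p\in\PR}\iint_{|u-p_\omega|\le\eps}g(p,\omega,u)\,du\,d\omega .
\end{equation}
Let $\chi\in C_c(\R^2)$ majorize the indicator of $[-L,L]\times[-1,1]$. From \eqref{6.2} we get
\begin{equation*}
\mu_\eps(F)\ll\E\sum_{z=(t,y)\in\Xi_Q}\chi(z)\,F\big((\Xi_Q\setminus\{z\})-(t,0)\big).
\end{equation*}
For bounded continuous $F$ the right side tends to $\Pi(F)\int\chi$. This follows from Theorem \ref{T3}, the uniform integrability in Lemma \ref{L8}, and Mecke's formula \cite[Theorem 4.1]{LP}.

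In both cases $\mu_\eps$ is dominated by measures which converge weakly to a multiple of $\Pi$. So the $\mu_\eps$ are tight along every sequence $\eps\to0$, and every limit $\mu$ satisfies $\mu\le C_h\Pi$.

\subsection{Invariance}
Fix $\lambda\in\R$. If $n=0$, adding $\lambda\eta/Q$ to $\omega_0$ changes $h$ by $o(1)$ and changes $\Xi^{(0)}$ by a linear map tending to $S_{0,\lambda}$. Thus $\mu$ is invariant.

Let $n\ge1$ and $0<\delta<1$. Let $\Omega_\delta$ consist of the initial data with $h\ne0$ for which each of the first $n$ flights keeps a distance at least $(1+\delta)\eps$ from all primes, other than the centers of the discs at its ends. Apply the flux bound behind \eqref{6.2} to passages with $\eps\le|u-p_\omega|\le(1+\delta)\eps$. It shows that the rest of $\{h\ne0\}$ has measure
\begin{equation*}
\ll Q^{-1}\cdot\varrho Q^2\cdot\delta\eps+o(1)\ll\delta+o(1).
\end{equation*}

Fix $q$ and vary $\omega_0$. As long as $p_1,\ldots,p_n$ do not change, \eqref{6.1} gives
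\begin{equation*}
db_{j+1}=db_j+\Big(\frac{Q\xi_{j+1}}\eps+O(1)\Big)d\omega_j,\qquad d\omega_{j+1}=d\omega_j-\frac{2\,db_{j+1}}{\sqrt{1-b_{j+1}^2}} .
\end{equation*}
By induction, uniformly near the support of $h$,
\begin{equation}\label{6.3}
\frac{db_{j+1}}{d\omega_j}=(1+o(1))\frac{Q\xi_{j+1}}\eps,\qquad\frac{d\omega_{j+1}}{db_{j+1}}=-\frac{2+o(1)}{\sqrt{1-b_{j+1}^2}} .
\end{equation}
So we may take $\omega_n$ as the parameter. Then $b_n$ has derivative $O(1)$, while $b_j$ and $\omega_j$ have derivative $O(\eps/Q)$ for $j<n$. When $\omega_n$ moves by at most $\eps$, the first $n$ flights move by $O(\eps^2)$. If we start in $\Omega_\delta$, no disc is gained or lost during this motion.

Divide $\T$ into equal arcs of length between $\eps/2$ and $\eps$. For fixed $q$, a \emph{cell} is a maximal interval of values of $\omega_0$ on which $p_1,\ldots,p_n$ and the arc containing $\omega_n$ are constant. We have just seen that $\omega_0\mapsto\omega_n$ maps a cell which meets $\Omega_\delta$ onto its whole arc. By \eqref{6.3} its derivative there is constant up to a factor $1+o(1)$. The function $h$ varies by $o(1)$ on the cell.

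On each such cell add $\lambda\eta/Q=o(\eps)$ to $\omega_n$. This preserves $d\omega_0$ up to $o(1)$ times the length of the cell, in total variation. It changes $b_n$ by $o(1)$, and therefore changes $\Xi^{(n)}$ by an affine map tending uniformly to $S_{0,\lambda}$.

Sum over the cells and integrate over $q$. For $F(\Xi)=\exp(-\sum_{z\in\Xi}\phi(z))$ with $0\le\phi\in C_c(\R^2)$ we obtain, using tightness,
\begin{equation*}
|\mu(F\circ S_{0,\lambda})-\mu(F)|\ll\delta .
\end{equation*}
Letting $\delta\to0$ proves the invariance.

\begin{proof}[Proof of Theorem \ref{T2}]
As $\lambda\to\infty$, $S_{0,\lambda}$ sends every compact subset of $\{t\ne0\}$ to infinity. So these shears act ergodically on $\Pi$, and every limit $\mu$ is a constant multiple of $\Pi$.

Let $(t,y)$ be the leftmost point of a configuration in $(0,\infty)\times[-\frac12,\frac12]$. Under $\Pi$ it is an almost surely continuous function of the configuration, and $(t,-2y)$ has law $\frac12e^{-\xi}\,d\xi\,db$. For $\Xi^{(n)}$ we have $(\xi_{n+1},b_{n+1})=(t,-2y)+o(1)$ outside a set of $\mu_\eps$-measure $o(1)$. Hence, for every bounded continuous $g$,
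\begin{equation*}
\int h\cdot g(\xi_{n+1},b_{n+1})\,dq\,d\omega_0=\Big(\iint g(\xi,b)\,\tfrac12e^{-\xi}\,d\xi\,db\Big)\int h\,dq\,d\omega_0+o(1).
\end{equation*}
Induction on $n$ gives vague convergence to the law stated in the theorem. That law has total mass one, so the convergence is weak.

In the limit only finitely many collisions occur in bounded time, and almost surely none occurs at a prescribed time. The state at time $t$ therefore converges in law to that of the Markov flight process with these independent flights and deflections. The forward equation of this process is \eqref{1.2}.
\end{proof}

\begin{remark}
Case (A) uses only \eqref{2.1} and the upper bound of Lemma \ref{L7}, which passes to subsets. Theorem \ref{T2} therefore holds for \emph{every} subset of $\PR$ which satisfies \eqref{2.1} with $\varrho$ replaced by $\theta\varrho$ for some $\theta>0$. One only has to replace $\ell_\eps$ by $\ell_\eps/\theta$.
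\end{remark}

\end{document}
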